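\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

{\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]}
\newtheorem{pro}[dfn]{Proposition}
\newtheorem{lmm}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\bfx}{\mathbf{x}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\NF}{NF}
\DeclareMathOperator{\wt}{wt}

\title[The stable classification of Bia\l ynicki-Birula schemes]
{The stable classification of Bia\l ynicki-Birula schemes\\ in Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C05; 13P10; 14L30; 14B05}
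\keywords{Hilbert scheme of points; standard sets; Bia\l ynicki-Birula decomposition; affine cone; universality; Murphy's law}

\begin{document}

\begin{abstract}
Evain and Lederer proved that the Bia\l ynicki-Birula functor of a monomial ideal is represented by a locally closed subscheme of the Hilbert scheme $H^n(\Aff^d)$. We determine which schemes arise in this way, up to a product with an affine space: they are exactly the positively graded affine cones over $\ZZ$ whose cotangent module at the vertex is free. All of them occur in dimension $d=3$, which is optimal. All of them also occur for the monic functors of any fixed negative weight with $\QQ$-linearly independent coordinates. For any fixed negative integral weight, every cone defined by quadrics occurs, so that Murphy's law holds in dimension three, nilpotents included.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

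\section{Introduction}

A weight $\xi\in\ZZ^d$ defines an action $\sigma\cdot(a_1,\dots,a_d)=(\sigma^{\xi_1}a_1,\dots,\sigma^{\xi_d}a_d)$ of $\Gm$ on $\Aff^d$, hence an action on the Hilbert scheme of points $H^n(\Aff^d)$. For a staircase $\Delta\subset\NN^d$ of cardinality $n$, the \emph{Bia\l ynicki-Birula functor} $H^{\xi,\Delta}$ parametrizes the families of ideals which tend to the monomial ideal $I^\Delta$ when $\sigma\to0$. The main theorem of Evain and Lederer \cite[Theorem~5.4]{EL} says that this functor is represented by a locally closed subscheme of $H^n(\Aff^d)$.

One would like to know which schemes these are. For $d\le2$ they are affine spaces. They can be reducible for $d=3$ \cite[Section~7]{EL}, and non-reduced for large $d$ \cite{J2}. In this paper we answer the question completely, up to a factor which is an affine space.

We work over $\ZZ$; the statements over other rings follow by base change. A \emph{cone} is a scheme $X=\Spec R$, where $R=\bigoplus_{j\ge0}R_j$ is a finitely generated graded ring with $R_0=\ZZ$. We call $X$ \emph{admissible} if the $\ZZ$-module $R_+/R_+^2$ is free. Equivalently,
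\[
R=\ZZ[\lambda_1,\dots,\lambda_\nu]/(f_1,\dots,f_p),
\]
where the variables have arbitrary positive weights and the $f_j$ are arbitrary homogeneous polynomials without constant or linear terms. Our main result is the following (Theorems \ref{thm:cone} and \ref{thm:main}).

\begin{thm*}
Every Bia\l ynicki-Birula functor is represented by an admissible cone, locally closed in the Hilbert scheme. Conversely, for every $d\ge3$ and every admissible cone $X$, there exist $\xi\in\ZZ^d$, a staircase $\Delta\subset\NN^d$ and a $\Gm$-equivariant isomorphism
\[
H^{\xi,\Delta}\simeq X\times\Aff^N,
\]
where $\Gm$ acts linearly on $\Aff^N$ with positive weights.
\end{thm*}

The substance of the theorem is the converse. The isomorphism is global and schematic: we do not pass to an open subset, a retract or the reduced structure. A cone over $\QQ$ or $\mathbb F_p$ is always the base change of an admissible cone, as one sees by lifting a minimal presentation. Over a prime field, therefore, all cones occur.

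One may ask for more, and fix the weight in advance. If the coordinates of $\xi\in\RR^d$ are linearly independent over $\QQ$, then $\xi$ orders the monomials totally, and we write $H^{\xi,\Delta}$ for the corresponding \emph{monic functor} of \cite{EL}. We will prove (Theorems \ref{thm:irrational} and \ref{thm:quadratic}):

\begin{thm*}
Fix $\xi\in\RR^3$ with negative coordinates. There exists a staircase $\Delta$ with $H^{\xi,\Delta}\simeq X\times\Aff^N$ in each of the following cases:
\begin{itemize}
\item the coordinates of $\xi$ are linearly independent over $\QQ$, and $X$ is any admissible cone;
\item $\xi$ is integral, and $X$ is any cone defined by quadratic forms in variables of weight one.
\end{itemize}
\end{thm*}

Consequently, for each negative integral weight, the Bia\l ynicki-Birula schemes in dimension three have all singularity types of finite type over $\ZZ$. Some are non-reduced everywhere, and some have a component in characteristic $p$ (Corollary \ref{cor:murphy}). The weight $(-1,-1,-1)$ gives the schemes of ideals with a prescribed monomial tangent cone.

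The classification cannot be made finer in the two obvious ways. The factor $\Aff^N$ cannot be removed (Proposition \ref{pro:line}), and in every dimension there is a non-zero weight for which some admissible cones do not occur (Proposition \ref{pro:smoothpoint}). We do not know whether all non-quadratic admissible cones occur for a fixed negative \emph{integral} weight. Earlier work is discussed in Section \ref{sec:literature}.

\medskip\noindent
\textbf{Proofs.} We first describe $X$ by a \emph{circuit}: a planar graph whose vertices carry truncated power series and whose edges impose congruences and collinearity conditions. We then represent this graph by homothetic triangles which touch along its edges. A triangle is the section of an orthant by a plane, so it corresponds to a monomial in three variables, and a point of contact corresponds to a syzygy. The circuit relations become the conditions for lifting these syzygies.

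The full torus $\Gm^3$ acts on $H^{\xi,\Delta}$, whereas $X$ may carry only one $\Gm$-action. So the multidegrees of the variables and equations of $X$ must be multiples of a single vector $v\in\ZZ^3$, and the remaining multidegrees must contribute only free parameters. For an irrational weight we achieve this by choosing $v$ through Diophantine approximation, which leaves boundedly many multidegrees to control. For an integral weight a whole plane of multidegrees intervenes, and we remove them by a change of variables.

\section{Bia\l ynicki-Birula schemes are admissible cones}

In this section we fix the notation and prove the direct half of the classification (Theorem~\ref{thm:cone}).

We order $\RR^d$ coordinatewise, and write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum. A \emph{staircase} is a finite non-empty set $\Delta\subset\NN^d$ such that $0\le e\le m\in\Delta$ implies $e\in\Delta$. Its \emph{outer corners} are the minimal elements of $\NN^d\setminus\Delta$. We regard $\xi\in\RR^d$ as a linear form, and write $\mathbf e_i$ for the standard basis vectors. For a ring $B$, let $B[\Delta]\subset B[\bfx]$ be the span of the monomials $\bfx^m$, $m\in\Delta$, and let $I^\Delta$ be the span of the other monomials.

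\begin{dfn}\label{dfn:H}
Let $H^{\xi,\Delta}(B)$ be the set of ideals $I\subset B[\bfx]$ such that
\begin{itemize}
\item $B[\bfx]=I\oplus B[\Delta]$; we call the projection $\NF$ onto $B[\Delta]$ the \emph{normal form};
\item for $e\notin\Delta$, the polynomial $\NF(\bfx^e)$ involves only monomials $\bfx^m$ with $\xi(m)<\xi(e)$.
\end{itemize}
\end{dfn}

This agrees with the functors of \cite{EL}. Indeed, by \cite[Proposition~2.7]{EL}, for integral $\xi$ the Bia\l ynicki-Birula functor consists of the ideals $I$ with $B[\bfx]/I$ locally free of rank $\#\Delta$ and $\mathrm{in}(I)=I^\Delta$, where initial forms collect the terms on which $\xi$ is maximal. By \cite[Lemma~2.6]{EL}, these conditions imply the first item, and in its presence the equality $\mathrm{in}(I)=I^\Delta$ is equivalent to the second item. When the coordinates of $\xi$ are independent over $\QQ$, the monic functor \cite[Definition~3.5]{EL} is given by the same conditions together with $x_i^r\in I$ for $\xi_i<0$ and $r\gg0$. This last condition follows from the second item.

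\begin{thm}\label{thm:cone}
The functor $H^{\xi,\Delta}$ is represented by an affine scheme with a $\ZZ^d$-graded coordinate ring, locally closed in $H^n(\Aff^d)$. This scheme depends on $\xi$ only through the finite set
\[
\mathcal A=\bigl\{(e,m):\ m\in\Delta,\ e\in\textstyle\bigcup_i(\Delta+\mathbf e_i)\setminus\Delta,\ \xi(m)<\xi(e)\bigr\}.
\]
If $\xi\in\ZZ^d$, it is an admissible cone for the action of $\Gm$.
\end{thm}

\begin{proof}
Take a variable $c_{e,m}$ of degree $m-e\in\ZZ^d$ for each $(e,m)\in\mathcal A$. Its weight under $\Gm$ is $\xi(e-m)>0$. Let $M_i$ be the matrix which sends $\bfx^p$, $p\in\Delta$, to $x_i\bfx^p$ if $p+\mathbf e_i\in\Delta$, and to $\sum_m c_{p+\mathbf e_i,m}\bfx^m$ otherwise. The multiplication matrices of any $I\in H^{\xi,\Delta}(B)$ have this shape. Conversely, commuting matrices of this shape define the ideal $I=\{f:f(M)\cdot1=0\}$, which is a complement of $B[\Delta]$. For $e\notin\Delta$, every term of $\NF(\bfx^e)=M^e\cdot1$ contains a variable $c$, which gives the second item of Definition \ref{dfn:H}. Thus $H^{\xi,\Delta}$ is defined by the equations $M_iM_j=M_jM_i$. It is closed in the open subscheme of $H^n(\Aff^d)$ where $\Delta$ is a basis.

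The commutators have no constant terms. The linear part of the entry $(m,p)$ of $M_iM_j$ is $c_{p+\mathbf e_i+\mathbf e_j,m}$ if $p+\mathbf e_j\in\Delta$, and $c_{p+\mathbf e_j,m-\mathbf e_i}$ otherwise, undefined variables being zero. So the linear part of each equation identifies two variables, kills one, or vanishes. The cotangent module at the vertex is therefore free.
\end{proof}

We shall eliminate variables by means of the following standard fact.

\begin{lmm}\label{lm:elim}
Consider a polynomial ring over $\ZZ$ in finitely many variables of positive real weights. Let $E_1,\dots,E_p$ be homogeneous elements whose linear parts, together with a set $V$ of variables, form a basis of the module of linear forms. Then the $E_i$ and the elements of $V$ form a system of coordinates.
\end{lmm}

\begin{proof}
They generate the ring, by induction on the weight. A surjective endomorphism of a Noetherian ring is bijective.
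\end{proof}

\begin{lmm}\label{lm:more}
Let $\xi\in\RR^d$ with $d\ge3$, let $\xi'=(\xi_1,\xi_2,\xi_3)$, and let $\Delta\subset\NN^3$. Then $H^{\xi,\Delta\times\{0\}}$ is equivariantly isomorphic to the product of $H^{\xi',\Delta}$ with an affine space.
\end{lmm}

\begin{proof}
A point of the first functor is generated by a point of the second and by polynomials $x_j-p_j$, $j>3$, where $p_j$ is an arbitrary combination of the $\bfx^m$ with $m\in\Delta$ and $\xi'(m)<\xi_j$.
\end{proof}

In Sections \ref{sec:circuits} to \ref{sec:quadratic}, the constructions take place in three variables, with $\eta:=-\xi\in\RR^3_{>0}$. The \emph{weight} of $e\in\ZZ^3$, or of a variable or equation of degree $e$, is $\eta(e)$. Thus the normal form of a monomial outside $\Delta$ involves only monomials of greater weight.

\section{Admissible cones are defined by planar circuits}\label{sec:circuits}

Our aim here is to put the equations of a cone in a planar form (Proposition \ref{pro:circuit}).

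Fix an integer $K\ge2$ and $v\in\ZZ^3$ with $\theta:=\eta(v)>0$, and put $t=\bfx^v$. Let $\Sigma$ be either the set $\{\beta\in\ZZ^3:0<\eta(\beta)\le K\theta\}$ or its subset $\{v,2v,\dots,Kv\}$. For a ring $B$, consider the algebra
\[
\Lambda=B\oplus\Lambda_+,\qquad \Lambda_+=\bigoplus_{\beta\in\Sigma}B\bfx^\beta,
\]
in which monomials of weight greater than $K\theta$ are zero. In the second case $\Lambda=B[t]/(t^{K+1})$.

\begin{dfn}
A \emph{circuit} is a finite connected graph, possibly with multiple edges, each edge of which is either a \emph{wire} with a \emph{precision} $k\in\{1,\dots,K\}$, or a \emph{gate} with a \emph{delay} $q\in\{1,\dots,K\}$ and a \emph{control} $z$. The control can be any vertex. By convention, gates have precision $K$.

A \emph{solution} assigns an element $A_y\in1+\Lambda_+$ to each vertex $y$, so that for each edge with ends $y,y'$:
\begin{itemize}
\item if it is a wire, $A_y-A_{y'}$ has no term of weight at most $k\theta$;
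\item if it is a gate, $A_y-A_{y'}\in B\,t^qA_z$.
\end{itemize}
\end{dfn}

A wire of precision $K$ says that $A_y=A_{y'}$. Hence the solutions are unchanged if we attach a pendant wire of precision $K$. They are also unchanged if we subdivide an edge, keep its label on one piece and make the other pieces wires of precision $K$.

We call a cone \emph{quadratic} if it is defined by quadratic forms in variables of weight one. Since $X$ may be replaced by $X\times\Aff^1$ in all our theorems, we assume from now on that $X\ne\Spec\ZZ$.

\begin{pro}\label{pro:circuit}
Let $X=\Spec R$ be an admissible cone. There exist $K$, a plane circuit $G$ with a vertex $o$ on its outer face, and polynomials $F_y\in1+R_1t+\dots+R_Kt^K$ with $F_o=1$, all depending only on $X$, such that for every $B$ the map
\[
(\lambda,A)\longmapsto\bigl(A\,F_y(\lambda)\bigr)_y
\]
is a bijection from $X(B)\times(1+\Lambda_+)$ to the set of solutions. If $X$ is quadratic, we may assume that $K=2$, that all delays are $1$, that $G$ has no bridge, and that the controls belong to a set of at least two vertices on the outer face.
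\end{pro}

\begin{proof}
Present $R$ by non-zero homogeneous relations $f_j$ without linear terms. For each weight of a variable, except the largest, add one variable of that weight and the relation that the variables of that weight sum to zero. We call these the \emph{linear relations}. Number all the variables $\lambda_1,\dots,\lambda_\nu$ so that their weights satisfy $q_1\le\dots\le q_\nu$. Let $K$ be the maximum of $2$, $q_\nu$ and the weights of the $f_j$.

Write each $f_j$ as a sum of monomials with coefficients $\pm1$, allowing repetitions. Choose a list $h_1,\dots,h_L$ of signed monomials, each with at least two factors, of weights $K\ge m_1\ge\dots\ge m_L$, such that:
\begin{itemize}
\item the summands of each $f_j$ form a block of consecutive entries, and these blocks are disjoint;
\item every monomial of weight at most $K$ with at least two factors is on the list.
\end{itemize}
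Put $\nu_l=\#\{i:q_i<m_l\}$, and write $h_l=\lambda_{i_l}\mu_l$. Then $1\le i_l\le\nu_l$.

\emph{The circuit.} It has a row of vertices $(0,i)$, $0\le i\le\nu$, and for each $l$ two rows $(2l-1,i)$ and $(2l,i)$, $0\le i\le\nu_l$. Put $o=(0,0)$. To a non-constant signed monomial $\mu$ of weight at most $K$ we attach an ordered pair of vertices $(y_\mu,y'_\mu)$. For $\mu=\lambda_i$ it is $((0,i),(0,i-1))$. For a monomial with several factors it is $((2l,0),(2l-1,0))$, for some $l$ with $h_l=\mu$. Changing the sign of $\mu$ reverses the pair. The edges are the following.
\begin{enumerate}
\item A gate of delay $q_i$ joins $(r,i-1)$ to $(r,i)$. Its control is $o$, except that it is $y_{\mu_l}$ for $(r,i)=(2l-1,i_l)$ and $y'_{\mu_l}$ for $(r,i)=(2l,i_l)$.
\item For $r\in\{2l-1,2l\}$, a wire joins $(r,i)$ to $(r-1,i)$. Its precision is $K$ if $(r,i)$ is $(2l-1,0)$ or $(2l,\nu_l)$, and $m_l-1$ otherwise.
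\item A wire of precision $K$ joins $o$ to $(0,i)$ whenever $q_i<q_{i+1}$.
\item A wire of precision $K$ joins $(2l-1,0)$ to $(2l',0)$ whenever $h_l,\dots,h_{l'}$ is the block of some $f_j$.
\end{enumerate}
The edges (1) and (2) form a grid in the shape of a Young diagram. We draw the edges (3) above it and the edges (4) on its left. This is a plane graph with $o$ on the outer face. In the quadratic case the grid is a rectangle, there are no edges (3), and the controls lie in the top row. This gives the last assertion.

\emph{Its solutions.} The group $1+\Lambda_+$ acts on the solutions by multiplication, so we may assume $A_o=1$. In a solution, the wires (2) show that $A_{r,i}-A_{0,i}$ has no term of weight at most $(m_l-1)\theta$ when $r\in\{2l-1,2l\}$. Hence the coefficient of $t^{q_i}$ in $A_{r,i}-A_{r,i-1}$ does not depend on $r$. Call it $\lambda_i$. If $z(r,i)$ denotes the control, we get
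\begin{equation}\label{eq:tree}
A_{r,i}-A_{r,i-1}=\lambda_it^{q_i}A_{z(r,i)},\qquad A_{2l-1,0}=A_{2l-2,0},\qquad A_{2l,\nu_l}=A_{2l-1,\nu_l}.
\end{equation}
The edges used in \eqref{eq:tree} form a spanning tree, and $t$ is nilpotent. So for any $\lambda\in B^\nu$ this linear system has a unique solution with $A_o=1$, given by integral polynomials $F_y$ in the $\lambda_it^{q_i}$. Following the rows $2l-1$ and $2l$ gives
\[
A_{2l,0}-A_{2l-1,0}=\lambda_{i_l}t^{q_{i_l}}\bigl(A_{y_{\mu_l}}-A_{y'_{\mu_l}}\bigr).
\]
By induction on the number of factors,
\begin{equation}\label{eq:increment}
A_{y_\mu}-A_{y'_\mu}=\mu(\lambda)t^{\wt\mu},\qquad A_{2l,0}-A_{2l-1,0}=h_l(\lambda)t^{m_l}.
\end{equation}
Thus the wires (3) express the linear relations, and the wires (4) express $f_j(\lambda)=0$.

It remains to check that for $\lambda\in X(B)$ the solution of \eqref{eq:tree} satisfies the other wires (2). We have $A_{y_\mu}\equiv A_{y'_\mu}\equiv1$ modulo $t^{\wt\mu}$. For $\mu=\pm\lambda_i$ this follows from the linear relations. Otherwise it follows from \eqref{eq:increment}, since the $m_l$ are non-increasing. Modulo $t^{m_l}$, the rows $2l-1$ and $2l$ therefore start at $1$ and have the same increments as row $0$. So they agree with row $0$ modulo $t^{m_l}$, as do all the rows above them.
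\end{proof}

\section{Planar circuits are contact graphs of triangles}\label{sec:triangles}

This section turns a drawing of a circuit into a configuration of orthants, with control over finitely many of its translates (Proposition \ref{pro:packing}).

Fix $\tau>0$, the plane $\Pi=\{\eta=\tau\}$ and the triangle $P=\Pi\cap\RR^3_{\ge0}$. A point $u\in\RR^3$ with $\eta(u)<\tau$ defines the closed triangle $\{p\in\Pi:p\ge u\}$, which we identify with $u$. Two triangles are disjoint if $\eta(u\vee u')>\tau$. If $\eta(u\vee u')=\tau$, they meet in the single point $u\vee u'$, called a \emph{contact}. A \emph{packing} is a finite set $U$ of triangles which meet only in contacts, no point belonging to three of them. Its \emph{contact graph} has vertex set $U$ and edge set the set $C$ of contacts.

\begin{pro}\label{pro:packing}
Let $\Gamma\subset\ker\eta$ be a finite set with $\Gamma\cap(-\Gamma)=\emptyset$, containing vectors $\bar v,2\bar v,\dots,K\bar v$. Consider a polygonal embedding of a circuit in $\Pi$, in which each gate $g$, of delay $q_g$, crosses transversally the translate by $-q_g\bar v$ of a given wire $w_g$.

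There is a packing whose contact graph is a subdivision of the circuit, with triangles arbitrarily small and arbitrarily close to the vertices and edges they represent, and with a marked contact $c_g$ on each gate, such that:
\begin{enumerate}
\item[(a)] For $c\in C$ and $\beta\in\Gamma$, the point $c+\beta$ lies in no triangle, unless $(c,\beta)=(c_g,q_g\bar v)$. The point $c_g+q_g\bar v$ is interior to a triangle $z_g$ of the wire $w_g$. Every triangle has an unmarked contact.
\item[(b)] If four contacts satisfy $c_1+c_2-c_3-c_4\in\Gamma-\Gamma$, then $(c_1,c_2)$ is $(c_3,c_4)$ or $(c_4,c_3)$. In particular $c_1-c_3\in\Gamma-\Gamma$ implies $c_1=c_3$.
\end{enumerate}
If $\eta$, $\tau$ and $\Gamma$ are rational, we may take $U\subset\QQ^3$. Suppose finally that the drawing lies in the interior of $P$, except for three leaves, the $i$-th of which is interior to the side $\{p_i=0\}$. Then we may also require:
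\begin{enumerate}
\item[(c)] $U\subset\RR^3_{\ge0}$, and the triangle $u$ of the $i$-th leaf has $u_i=0$. Every $p\in(C+\Gamma)\cap P$ has positive coordinates, and for every contact $c=u\vee u'$, so does one of the points $p-c+u$, $p-c+u'$.
\end{enumerate}
\end{pro}

\begin{proof}
\emph{The drawing.} Call the vertices and the bends of the drawing \emph{nodes}. For a direction $h\in\ker\eta$, let $J(h)$ be the set of indices of its negative coordinates. Modify the drawing near the vertices, other than the three boundary leaves, so that all edges leave them in directions with $J(h)=\{1\}$. By cutting corners, arrange that the two directions leaving a bend have different sets $J$.

Now move the nodes slightly into general position, keeping the boundary leaves on their sides. The prescribed crossings persist. No segment is parallel to a side of $P$ or to a non-zero sum or difference of two elements of $\Gamma\cup\{0\}$, and the lines supporting any three distinct segments can be moved independently. So the resulting drawing $Z$ has the following properties.
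\begin{itemize}
\item For $\beta\in\Gamma$, the drawings $Z$ and $Z+\beta$ meet transversally, away from their nodes, and $Z+\beta$ misses the corners of $P$.
\item No three of the drawings $Z+\gamma$, $\gamma\in\{0\}\cup\Gamma\cup(-\Gamma)$, have a common point.
\end{itemize}
Call $p\in Z$ a \emph{source} if $p+\beta\in Z$ for some $\beta\in\Gamma$. There are finitely many sources, and each determines its $\beta$. No node and no source lies on $Z+\Gamma$.

\emph{The triangles.} Let $p$ be a node other than a boundary leaf. We can choose $r\in\RR^3_{>0}$, and scale the directions $h$ leaving $p$, so that $h_j=-r_j$ for all $j\in J(h)$. At a vertex, take $r=(1,1,1)$. At a bend, at most two different ratios of coordinates of $r$ are prescribed. For a small $\rho>0$, place at $p$ the triangle $p-\rho r$. The segment of direction $h$ leaves it at $p+\rho h$.

Subdivide the parts of the segments which are outside these triangles. Around each source, leave an interval of radius $\rho$ with no subdivision point in its interior, except that the prescribed crossing on a gate $g$ is itself a subdivision point $c_g$. Elsewhere use a mesh $\rho'\ll\rho$. To each interval $[c,c']$ of the subdivision attach the triangle $c\wedge c'$.

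Along a segment every coordinate is strictly monotone. Hence an open interval is interior to its triangle, consecutive triangles meet exactly in their common subdivision point, and non-consecutive ones are disjoint. The point $p+\rho h$ agrees with $p-\rho r$ exactly in the coordinates in $J(h)$. So the triangle at $p$ meets the first triangle of the segment exactly in $p+\rho h$, and misses the later ones. All other pairs are disjoint when $\rho$, and then $\rho'$, are small. We have obtained a packing with the required contact graph, in which every triangle has an unmarked contact.

\emph{Property} (a). The triangles placed at the nodes and the sources miss $Z+\Gamma$ when $\rho$ is small. The other triangles lie within $O(\rho')$ of $Z$. If $(c,\beta)$ is not of the form $(c_g,q_g\bar v)$, then by transversality the distance from $c+\beta$ to $Z$ is at least a constant multiple of $\rho$. So $c+\beta$ lies in no triangle. Finally, we choose the subdivision so that no $c_g+q_g\bar v$ is a subdivision point.

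\emph{Property} (b). Everything obtained so far persists if we vary slightly and independently the value of $\rho$ at each node and the position of each interior subdivision point. Each contact depends affinely on exactly one of these parameters. Contacts share a parameter only if they are on the triangle of the same node, and their velocities are then the vectors $h$ at this node. These vectors, together with $0$, have distinct sums of unordered pairs. Indeed, at a bend they are two independent vectors, and at a vertex they are general points of the affine line $h_1=-1$ in $\ker\eta$. Therefore $c_1+c_2-c_3-c_4$ is a non-constant affine function of the parameters, outside the two trivial cases. For general parameters it avoids the finite set $\Gamma-\Gamma$. When the data are rational, all the choices can be made rational.

\emph{Property} (c). The first assertion is clear from the construction. For general parameters, no point of $C+\Gamma$ has a zero coordinate. Since $Z+\Gamma$ misses the corners of $P$, a point $p\in(C+\Gamma)\cap P$ has two coordinates bounded below independently of $\rho$. These stay positive after subtracting the small vectors $c-u$ and $c-u'$. In the third coordinate, one of $c-u$ and $c-u'$ vanishes, because $c=u\vee u'$.
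\end{proof}

\section{Admissible cones are stably Bia\l ynicki-Birula schemes}\label{sec:main}

In this section we prove the classification (Theorem \ref{thm:main}) and its version for a fixed irrational weight (Theorem \ref{thm:irrational}). We begin with a class of staircases for which the equations of $H^{\xi,\Delta}$ are orthogonality relations.

\begin{lmm}\label{lm:apolar}
Let $T>0$, and let $U,W\subset\NN^3\setminus\{0\}$ be finite sets such that:
\begin{enumerate}
\item[(i)] $\eta(u)\le T$ for $u\in U$, and $\eta(u\vee u')>T$ for distinct $u,u'\in U$;
\item[(ii)] $\eta(w)>T$ for $w\in W$, and $\eta(w\wedge w')\le T$ for distinct $w,w'\in W$;
\item[(iii)] $u\not\le w$ for all $u\in U$ and $w\in W$;
\item[(iv)] the set $\Delta''=\{e\in\ZZ^3:\eta(e)>T,\ e\le w\text{ for some }w\in W\}$ is contained in $\NN^3$.
\end{enumerate}
Then $\Delta=\{e\in\NN^3:\eta(e)\le T,\ e\not\ge u\text{ for all }u\in U\}\cup\Delta''$ is a staircase. Consider the polynomials and the linear forms on $B[\bfx]$
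\[
f_u=\bfx^u+\sum_{\substack{m\in\Delta\\ \eta(m)>\eta(u)}}a_{u,m}\bfx^m,\qquad
\varphi_w=(\bfx^w)^*+\sum_{\substack{e\in\NN^3\setminus\Delta\\ \eta(e)<\eta(w)}}b_{e,w}(\bfx^e)^*,
\]
where $(\bfx^e)^*$ extracts the coefficient of $\bfx^e$, $\deg a_{u,m}=m-u$ and $\deg b_{e,w}=w-e$. Then $H^{-\eta,\Delta}$, with its $\ZZ^3$-grading, is defined in the variables $a,b$ by the equations
\[
\varphi_w(\bfx^gf_u)=0\qquad(u\in U,\ w\in W,\ g\in\NN^3).
\]
\end{lmm}

\begin{proof}
Condition (iii) shows that $\Delta$ is a staircase. An ideal $I\in H^{-\eta,\Delta}(B)$ gives the solution $f_u=\bfx^u-\NF(\bfx^u)$, $\varphi_w=(\bfx^w)^*\circ\NF$.

Conversely, take a solution. Let $J$ be the ideal spanned by the monomials of weight greater than $T$, and let $J'$ be the ideal of those $h\in J$ with $\varphi_w(\bfx^gh)=0$ for all $w$ and $g$. The condition indexed by $(w,g)$ is empty if $\eta(w-g)\le T$. By (ii) and (iv), the other conditions are indexed bijectively by the elements $m=w-g\in\Delta''$. The form indexed by $m$ takes the value $1$ on $\bfx^m$, and vanishes on all other monomials of weight at least $\eta(m)$. By triangularity $J=J'\oplus B[\Delta'']$, and each monomial of $J$ outside $\Delta''$ is congruent modulo $J'$ to a combination of monomials in $\Delta''$ of greater weight.

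If $e\notin\Delta$ and $\eta(e)\le T$, then by (i) there is a unique $u\le e$. The polynomial $\bfx^{e-u}f_u$ is $\bfx^e$ plus terms of greater weight. These polynomials and $J'$ span a complement $I$ of $B[\Delta]$, with normal forms as in Definition \ref{dfn:H}. It is an ideal, since the equations give $\bfx^gf_u\in J'$ whenever $\eta(u+g)>T$.

The ideal $I$ contains the $f_u$ and is killed by the $\varphi_w$, so the first construction returns the given solution. If the solution comes from an ideal $I_0$, then $I_0\cap J\subset J'$, and both are complements of $B[\Delta'']$ in $J$. So they are equal. Hence $I\subset I_0$, and $I=I_0$ since both are complements of $B[\Delta]$.
\end{proof}

We write $|\cdot|$ for the Euclidean norm.

\begin{dfn}
A sequence $(\eta_s,v_s)$ in $\RR^3_{>0}\times\ZZ^3$ is \emph{$K$-sparse} with limit $\eta\in\RR^3_{>0}$ if
\begin{itemize}
\item $\eta_s\to\eta$, $|v_s|\to\infty$, and $\theta_s:=\eta_s(v_s)$ is positive and tends to $0$;
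\item there is $\varepsilon>0$ such that every non-zero $\beta\in\ZZ^3$ with $|\eta_s(\beta)|\le2K\theta_s$ satisfies $|\beta|\ge\varepsilon|v_s|$.
\end{itemize}
\end{dfn}

\begin{pro}\label{pro:realize}
Let $X=\Spec R$ be an admissible cone, $K$ as in Proposition \ref{pro:circuit}, and $(\eta_s,v_s)$ a $K$-sparse sequence. For infinitely many $s$, there is a staircase $\Delta$ and a $\ZZ^3$-graded isomorphism $H^{-\eta_s,\Delta}\simeq X\times\Aff^N$, where $R_j$ has degree $jv_s$ and the coordinates of $\Aff^N$ are homogeneous.
\end{pro}

\begin{proof}
We write $v$, $\theta$, $M$ for $v_s$, $\theta_s$, $|v_s|$. Weights of lattice points are taken with respect to $\eta_s$, and $\Sigma=\{\beta\in\ZZ^3:0<\eta_s(\beta)\le K\theta\}$. All assertions are made for large $s$.

\emph{Step 1: the packing.} Choose $\tau$ so that the triangle $P$ attached to the limit $\eta$ contains a disc of radius $3K$. Let $D$ be the concentric open disc of radius $K$. Choose $\kappa>K$ larger than the diameter of $\{p\ge0:\eta(p)\le\tau+1\}$. Every point of $\NN^3$ used below has weight at most $M\tau+o(M)$. So only the elements of $\Sigma^0=\{\beta\in\Sigma:|\beta|\le\kappa M\}$ can occur as differences of such points.

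The sets $\Sigma^0/M$ are bounded and $\varepsilon$-separated. After passing to a subsequence, we can label their elements so that $\beta/M\to\bar\beta$, where $\beta\mapsto\bar\beta$ is a bijection from $\Sigma^0$ to a finite set $\Gamma\subset\ker\eta$. This set contains $\bar v,\dots,K\bar v$, and $|\bar v|=1$. A sum of two elements of $\Sigma$ has norm at least $\varepsilon M$, so $\Gamma\cap(-\Gamma)=\emptyset$.

Take the circuit of Proposition \ref{pro:circuit}. For each gate $g$, attach a pendant wire $w_g$ of precision $K$ to its control. Draw the result in $D$, and join $o$ to the three sides of $P$ by three more pendant wires of precision $K$. A piecewise linear homeomorphism supported in $D$ can take any finite list of distinct points of $D$ to any other such list. We may therefore assume that each gate $g$ meets $w_g-q_g\bar v$, and, after a local modification, that it crosses it transversally. Proposition \ref{pro:packing} gives a packing $\bar U$ satisfying (a), (b) and (c). We regard its contact graph as the subdivided circuit, the gate $g$ being the contact $\bar c_g$, with control $\bar z_g$. Its solutions are those of Proposition \ref{pro:circuit}.

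\emph{Step 2: the staircase.} For $\bar u\in\bar U$, let $u\in\NN^3$ be the coordinatewise integer part of $M\bar u$. These points form a set $U$. A contact $\bar c=\bar u\vee\bar u'$ gives a point $c=u\vee u'$, still called a contact; let $k(c)$ be its precision. Put $T=\min_c\eta_s(c)-1=M\tau+o(M)$ and
\[
W=\bigl\{c+\beta\in\NN^3:\ \beta\in\Sigma,\ \eta_s(\beta)\le k(c)\theta,\ (c,\beta)\ne(c_g,q_gv)\text{ for all }g\bigr\}.
\]
Condition (i) of Lemma \ref{lm:apolar} holds, and even $\eta_s(u)+K\theta\le T$. By (b), the limits $\bar w=\bar c+\bar\beta$ are distinct points of $\Pi$, which gives (ii). Property (a) gives (iii), as well as $c_g+q_gv\ge z_g$. By (c), the $\bar w$ have positive coordinates, which gives (iv). Let $\Delta$ be the staircase of the lemma.

Put $A_u=\bfx^{-u}f_u$. The non-trivial equations are
\[
E(u,w,\delta):\quad\varphi_w(\bfx^{w-\delta}A_u)=0,\qquad\text{for }u\le w-\delta,\ \eta_s(\delta)>0.
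\]
This equation has degree $\delta$. Its linear part is $b_{w-\delta,w}+a_{u,u+\delta}$. Since $u+\delta\le w$, the second variable is present exactly when $u+\delta\in\NN^3$.

Call $(w,\delta)$ \emph{double} if $w-\delta\ge u\vee u'$ for some $u\ne u'$. Then $u\vee u'$ has weight at most $M\tau+o(M)$, so it is a contact $c$. The non-negative vector $w-\delta-c$ has weight $o(M)$, so
\begin{equation}\label{eq:double}
\delta=w-c+o(M),
\end{equation}
uniformly in $\delta$. As distinct contacts have distinct limits, no third element of $U$ is below $w-\delta$.

\emph{Step 3: the equations of weight greater than $K\theta$.} Fix $\delta$ with $\eta_s(\delta)>K\theta$. We claim that at most one pair $(w,\delta)$ is double. Let $w=c_1+\beta$ and $w'=c_1'+\beta'$ give double pairs, with contacts $c$ and $c'$ in \eqref{eq:double}. Then $\bar w-\bar c=\bar w'-\bar c'$. By (b), either $c=c_1$ or $c=c'$. In the first case, $c\le w-\delta$ gives $\delta\le\beta$, contradicting $\eta_s(\delta)>K\theta$. In the second case $\bar w=\bar w'$, so $w=w'$.

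If $(w,\delta)$ is double, then by (c) and \eqref{eq:double} one of $u+\delta$ and $u'+\delta$ lies in $\NN^3$, say the first. The linear parts of the equations of degree $\delta$ can thus be solved in triangular fashion: first for $a_{u,u+\delta}$, using the difference of the two equations of the double pair if there is one, and then for the $b_{w-\delta,w}$.

By Lemma \ref{lm:elim}, the equations of weight greater than $K\theta$ are part of a system of coordinates containing all variables of weight at most $K\theta$. Up to a factor which is an affine space, we may therefore keep only the variables and equations of weight at most $K\theta$. From now on $A_u\in1+\Lambda_+$.

\emph{Step 4: the remaining equations.} Let $\alpha\in\Sigma$ with $u+\alpha\in\NN^3$. If $u+\alpha\ge u'$ for some $u'\in U$, then $\bar c+\bar\alpha\ge\bar u'$ for every contact $\bar c$ of $\bar u$, contrary to (a). So $u+\alpha\in\Delta$. The only restriction on the support of $A_u$ is thus that $\bfx^uA_u$ be a polynomial.

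Fix $w=c+\beta\in W$, with $c=u\vee u'$. If $\delta\in\Sigma$ and $(w,\delta)$ is double, then \eqref{eq:double} and (b) force $\delta=\beta$. For each $\delta$ which gives an equation involving $w$, we use one such equation to eliminate $b_{w-\delta,w}$. A single equation remains for $w$, namely
\begin{equation}\label{eq:remain}
\varphi_w\bigl(\bfx^c(A_u-A_{u'})\bigr)=0.
\end{equation}

Let $\eta_s(\alpha)>0$ and $c+\alpha\in\NN^3$, with $(c,\alpha)$ not of the form $(c_g,q_gv)$. Then $c+\alpha$ either has greater weight than $w$ or belongs to $W$. So $\varphi_w(\bfx^{c+\alpha})$ is $1$ if $\alpha=\beta$, and $0$ otherwise. If $c$ is a wire, \eqref{eq:remain} therefore reads
\[
[\bfx^\beta](A_u-A_{u'})=0,
\]
where the brackets denote a coefficient. Suppose that $c$ is a gate, with delay $q$ and control $z$. Then $\varphi_w(\bfx^{c+qv})=-[\bfx^\beta](t^qA_z)$. Indeed, this is the equation $E(z,w,\beta-qv)$ if $\eta_s(\beta)>q\theta$, and both sides vanish otherwise. So \eqref{eq:remain} reads
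\[
[\bfx^\beta](A_u-A_{u'})=[t^q](A_u-A_{u'})\cdot[\bfx^\beta](t^qA_z).
\]

Among the $\beta\in\Sigma$ of weight at most $k(c)\theta$, we omitted from $W$ the value $qv$ at a gate and the values with $c+\beta\notin\NN^3$. For the former, the last equation is a tautology. For the latter, all the coefficients of $\bfx^\beta$ above vanish, because $\bfx^cA_u$, $\bfx^cA_{u'}$ and $\bfx^ct^qA_z$ are polynomials. The equations \eqref{eq:remain} therefore say exactly that $(A_u)$ is a solution of the circuit. The variables $b$ which were not eliminated do not occur in them.

\emph{Step 5: conclusion.} Up to an affine space, we are left with the solutions $A_u=A\,F_u(\lambda)$, $\lambda\in X(B)$, for which all the $\bfx^uA_u$ are polynomials. On the three wires leading to the sides of $P$ we have $A_u=A$. By (c), every exponent of $A$ then lies in $\NN^3$. As $K\theta$ is smaller than each coordinate of $\eta_s$, this forces $A=1$. Conversely, if $A=1$, the condition holds on these three wires. It holds for the other triangles too: they are close to $D$, so $u+jv\in\NN^3$ for $0\le j\le K$. The remaining scheme is thus $X$, with $R_j$ in degree $jv$. All the eliminations respected the $\ZZ^3$-grading.
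\end{proof}

\begin{lmm}\label{lm:sparse}
Let $\eta\in\RR^3_{>0}$ and $K\ge2$.
\begin{enumerate}
\item If the coordinates of $\eta$ are linearly independent over $\QQ$, there is a $K$-sparse sequence with $\eta_s=\eta$ for all $s$.
\item Let $v_s$ be primitive vectors with $|v_s|\to\infty$ and $\eta(v_s)/|v_s|\to0$. For large $s$ there are $\eta_s$ such that $(\eta_s,v_s)$ is $K$-sparse with limit $\eta$, and $\eta_s/\theta_s\in\ZZ^3$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) Let $v_s$ minimize $|\eta(\beta)|\,|\beta|^{1/2}$ among the $\beta\in\ZZ^3$ with $0<|\beta|\le s$, its sign being chosen so that $\theta_s>0$. By Dirichlet's approximation theorem, this minimum tends to $0$. Hence $\theta_s\to0$ and $|v_s|\to\infty$. If $0<|\beta|\le|v_s|$ and $|\eta(\beta)|\le2K\theta_s$, minimality gives $|\beta|\ge|v_s|/(4K^2)$.

(2) Choose linear forms $\zeta_s\to\eta$ whose kernel in $\ZZ^3$ is exactly $\ZZ v_s$. Since $v_s$ is primitive, the integral forms with value $1$ on $v_s$ form a translate of a full lattice in the plane $v_s^\perp$. So for each real $Q>0$ there is such a form $\omega$ whose distance to $Q\zeta_s$ is bounded independently of $Q$. For large $Q$, we have $|\omega(\beta)|>2K$ for the finitely many $\beta$ with $0<|\beta|<|v_s|$. Take $\eta_s=\omega/Q$, with $Q$ large enough in terms of $s$. Then $\theta_s=1/Q$, and $\varepsilon=1$ works.
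\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a cone and $d\ge3$. The following conditions are equivalent:
\begin{enumerate}
\item $X$ is admissible;
\item there exist $\xi\in\ZZ^d$, a staircase $\Delta\subset\NN^d$ and a $\Gm$-equivariant isomorphism $H^{\xi,\Delta}\simeq X\times\Aff^N$, where $\Gm$ acts linearly on $\Aff^N$ with positive weights.
\end{enumerate}
\end{thm}

\begin{proof}
Under (2), the cotangent module of $X$ at the vertex is a direct summand of that of $H^{\xi,\Delta}$, so it is free by Theorem \ref{thm:cone}. For the converse, Lemma \ref{lm:more} reduces us to $d=3$. Apply Lemma \ref{lm:sparse}(2) to $\eta=(1,1,1)$ and $v_s=(s,1,-s-1)$, and then Proposition \ref{pro:realize}. The weight $\xi=-\eta_s/\theta_s$ is integral and defines the same functor as $-\eta_s$. Since $\xi(v_s)=-1$, the group $\Gm$ acts on $R_j$ with weight $j$.
\end{proof}

\begin{thm}\label{thm:irrational}
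Let $\xi\in\RR^3_{<0}$ have $\QQ$-linearly independent coordinates. For every admissible cone $X$ there is a staircase $\Delta$ with $H^{\xi,\Delta}\simeq X\times\Aff^N$. The same $\Delta$ works for all weights, in particular all integral weights, whose direction is close enough to that of $\xi$.
\end{thm}

\begin{proof}
The first assertion follows from Lemma \ref{lm:sparse}(1) and Proposition \ref{pro:realize}. The second holds because the set $\mathcal A$ of Theorem \ref{thm:cone} is constant near $\xi$.
\end{proof}

The same construction applies to the classical Gr\"obner strata of homogeneous ideals.

\begin{cor}
For every admissible cone $X$, there exist a monomial order in three variables and a staircase $\Delta$ such that the scheme of homogeneous ideals with initial ideal $I^\Delta$ is isomorphic to $X\times\Aff^N$.
\end{cor}

\begin{proof}
Take the sequence used for Theorem \ref{thm:main}. For each $s$, sparseness with $\varepsilon=1$ consists of finitely many strict inequalities, so we may perturb $\eta_s$ to have $\QQ$-independent coordinates. In $H^{-\eta_s,\Delta}$, the homogeneous ideals are defined by the vanishing of the homogeneous functions of non-zero total degree. Since $v_s$ has total degree $0$, this only kills some coordinates of the affine space. On homogeneous polynomials, $-\eta_s$ selects the same initial terms as the monomial order given by $(Q,Q,Q)-\eta_s$, with $Q$ large and general.
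\end{proof}

\section{Quadratic cones occur for every negative integral weight}\label{sec:quadratic}

We now fix the torus. The elements of small weight in $\ZZ^3$ are no longer sparse, and we replace sparseness by a connectivity argument.

\begin{thm}\label{thm:quadratic}
Let $\xi\in\ZZ^3_{<0}$ and let $X$ be a quadratic cone. There is a staircase $\Delta$ with $H^{\xi,\Delta}\simeq X\times\Aff^N$. If $\xi$ is primitive, the isomorphism is $\Gm$-equivariant.
\end{thm}

\begin{proof}
We may assume that $\eta=-\xi$ is primitive. Take $\tau=1$ and a non-zero rational vector $\bar v\in\ker\eta$. Choose an affine function on $\RR^3$, the \emph{abscissa}, which increases by $1$ under translation by $\bar v$.

\emph{Step 1: the packing.} Let $G$ be the circuit of Proposition \ref{pro:circuit}, with $K=2$. Let $z_0,\dots,z_\nu$ be its top row, which contains the controls. Draw $G$ in a very small disc $D\subset\Pi$ at abscissa $0$. Draw $\nu+1$ segments parallel to $\bar v$, the \emph{rails}, from abscissa $0.5$ to abscissa $1.1$, on distinct lines which meet $D$. Join consecutive rails by a \emph{rung} at each of their two ends. The rails and the rungs form the \emph{ladder}. Join $z_i$ to the left end of the $i$-th rail by an edge running from $D$ to abscissa $0.5$. This can be done without crossings, because the $z_i$ lie in order on the outer face. Neither the ladder nor the whole graph has a bridge. The new edges, and all their pieces after subdivision, are wires of precision $1$.

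By a homeomorphism supported in $D$, make each gate with control $z_i$ cross transversally the translate by $-\bar v$ of the $i$-th rail. Proposition \ref{pro:packing}, with $\Gamma=\{\bar v,2\bar v\}$, gives a rational packing $\bar U$. Translate the whole picture by a large integral multiple of $(1,1,1)$, changing $\tau$ accordingly. For a large and sufficiently divisible integer $M$, put
\[
U=M\bar U\subset\NN^3,\qquad T=M\tau,\qquad v=M\bar v+v_0,
\]
where $v_0\in\ZZ^3$ is fixed with $\eta(v_0)=1$. The contacts have weight exactly $T$, and the other points $u\vee u'$ have weight greater than $T+2$. We measure abscissae after division by $M$. We may assume that all the abscissae mentioned are accurate to within $0.01$.

Let $C_0$ be the set of contacts on the edges of $G$, and $C_2\subset C_0$ the set of those of precision $2$. Let $C_1$ consist of one contact on each rung. Put
\[
\Delta=\bigl\{e\in\NN^3:\ \eta(e)\le T+1,\ e\notin C_1+v,\ e\not\ge u\text{ for all }u\in U\bigr\}\ \cup\ (C_2+2v).
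\]
The points of $C_1+v$ have weight $T+1$ and abscissa $1.5$ or $2.1$. Those of $C_2+2v$ have weight $T+2$ and abscissa $2$. So no point of $C_2+2v$ lies above a point of $U$ or of $C_1+v$, and $\Delta$ is a staircase. Its outer corners of weight at most $T+1$ are the elements of $U\cup(C_1+v)$.

\emph{Step 2: the equations.} For each outer corner $g$, put $A_g=1+\sum_\alpha a_\alpha(g)\bfx^\alpha$. Here $a_\alpha(g)$ is a variable if $\eta(\alpha)>0$ and $g+\alpha\in\Delta$, and is zero otherwise. For each $e\in\NN^3\setminus\Delta$, choose an outer corner $g(e)\le e$. We work modulo the monomials of weight greater than $T+2$, which belong to every ideal of $H^{\xi,\Delta}$. The polynomials $\bfx^eA_{g(e)}$ span a complement $I$ of $B[\Delta]$. The $\bfx^gA_g$ generate a point of $H^{\xi,\Delta}$ if and only if
\[
\bfx^e(A_g-A_{g'})\in I\qquad\text{whenever }e\ge g\vee g',
\]
and each point arises uniquely in this way. The condition is empty if $\eta(e)\ge T+2$. Otherwise $g\vee g'$ is a contact $c$, and $e$ is $c$ or some $c+\mathbf e_i$. The condition at $c$ implies the one at $c+\mathbf e_i$, since $x_i\bfx^{e'}A_{g(e')}\in I$ whenever $e'\notin\Delta$ and $\eta(e')\ge T+1$.

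For a contact $c=u\vee u'$, write $D_\alpha(c)=a_\alpha(u)-a_\alpha(u')$. For $\alpha$ of weight $1$, say that $c$ is \emph{$\alpha$-cut} if $c+\alpha\in\NN^3\setminus\Delta$. Note that $D_\alpha(c)=0$ identically if $c+\alpha\notin\NN^3$. Reducing $\bfx^c(A_u-A_{u'})$ modulo $I$, we find that the equations of $H^{\xi,\Delta}$ are
\begin{align}
D_\alpha(c)&=0&&\text{if $\eta(\alpha)=1$ and $c$ is not $\alpha$-cut},\label{eq:one}\\
D_\delta(c)&=\sum_{\alpha:\ c\text{ is $\alpha$-cut}}D_\alpha(c)\,a_{\delta-\alpha}\bigl(g(c+\alpha)\bigr)&&\text{if }c+\delta\in C_2+2v.\label{eq:two}
\end{align}
The equations \eqref{eq:one} identify or kill variables, so they define an affine space. We work on this space.

If $\delta\ne2v$, property (b) shows that there is at most one equation \eqref{eq:two} of degree $\delta$. In it, $a_\delta(u)$ is a variable: we have $u+\delta\le c+\delta\in\Delta$, and $u+\delta\in\NN^3$ because of our translation. This variable occurs in no other equation, so we eliminate it. Only the equations with $\delta=2v$ remain, one for each $c\in C_2$.

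\emph{Step 3: removing the degrees $\alpha\ne v$.} Fix $\alpha\ne v$ of weight $1$, and put $\beta=2v-\alpha$. We claim that $a_\beta(g(c+\alpha))$ takes the same value $\gamma_\alpha$ for all $\alpha$-cut contacts $c\in C_0$. If there is no such contact, we put $\gamma_\alpha=0$.

Suppose first that $c+\alpha\in C_1+v$ for some $c\in C_0$. This $c$ is unique by (b), since $C_0\cap C_1=\emptyset$. The set $C_0+\alpha$ has abscissa near $1.5$ or $2.1$, so none of its points lies above an element of $U$. Thus $c$ is the only $\alpha$-cut contact of $C_0$, and the claim holds.

Otherwise, the corners $g(c+\alpha)$ in question all belong to $U$. Assuming that there is one, the shift $\sigma$ of abscissa produced by $\alpha$ is at most $1.12$. We choose a bridgeless connected subgraph containing these corners.
\begin{itemize}
\item If $\sigma\le0.7$, take the whole contact graph.
\item If $\sigma>0.7$, take the ladder.
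\end{itemize}
In both cases, for every contact $c'$ of the subgraph, the point $c'+\beta$ has abscissa greater than $1.2$. So $c'$ can be $\beta$-cut only if $c'+\beta\in C_1+v$. Since $\beta\ne v$, property (b) allows at most one such $c'$. The subgraph stays connected when this contact is removed. By \eqref{eq:one}, $a_\beta$ is constant on it. This proves the claim.

\emph{Step 4: conclusion.} By (a) and our translation, $u+v$ and $u+2v$ belong to $\Delta$ for all $u\in U$. We can therefore make the change of variables
\[
a'(u)=a_{2v}(u)-\sum_{\eta(\alpha)=1,\ \alpha\ne v}\gamma_\alpha\,a_\alpha(u).
\]
Again by (a), the $v$-cut contacts are the gates and the elements of $C_1$. Outside $G$, the equations \eqref{eq:one} of degree $v$ thus only propagate the value $a_v(z_i)$ to the $i$-th rail and the adjacent parts of the rungs. By Step 3 and \eqref{eq:one}, the equation \eqref{eq:two} of degree $2v$ at $c=u\vee u'\in C_2$ becomes $a'(u)=a'(u')$ if $c$ is a wire, and
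\[
a'(u)-a'(u')=\bigl(a_v(u)-a_v(u')\bigr)\,a_v(z_i)
\]
if $c$ is a gate with control $z_i$. So the equations of degrees $v$ and $2v$ on $G$ say exactly that the elements $1+a_v(u)t+a'(u)t^2$ form a solution of the subdivided circuit $G$ in $B[t]/(t^3)$. By Proposition \ref{pro:circuit}, they define $X\times\Aff^2$. All other remaining variables are free, and all the substitutions were homogeneous.
\end{proof}

\begin{cor}\label{cor:murphy}
Let $\xi\in\ZZ^d$ have at least three negative coordinates. For every affine scheme $Y$ of finite type over $\ZZ$, some $H^{\xi,\Delta}$ has an open subscheme isomorphic to $Y\times\Gm\times\Aff^N$. In particular, the schemes $H^{\xi,\Delta}$ satisfy Murphy's law in the sense of \cite{Va}. One of them is non-reduced at every point, and for each prime $p$ one of them has an irreducible component lying over $\mathbb F_p$.
\end{cor}

\begin{proof}
After adding variables, $Y$ is defined by equations of degree at most two. Homogenize them to degree exactly two with a new variable $\lambda_0$. This gives a quadratic cone in which the locus where $\lambda_0$ is invertible is $Y\times\Gm$. Apply Theorem \ref{thm:quadratic} and Lemma \ref{lm:more}. For the last assertions, use the rings $\ZZ[\lambda]/(\lambda^2)$ and $\ZZ[\lambda]/(p\lambda^2)$.
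\end{proof}

\section{Limits of the classification}

We show here that the bound on $d$ and the affine factor in Theorem \ref{thm:main} are necessary, and that the weight cannot be prescribed arbitrarily. We work over an algebraically closed field $k$.

For $d\le2$, the Hilbert scheme is smooth \cite{Fo}, so the $H^{\xi,\Delta}$ are affine spaces by the theorem of Bia\l ynicki-Birula \cite{BB}; see also \cite{ES}. Thus $d=3$ is optimal. The next proposition shows that $\Spec k[\lambda]/(\lambda^2)$ is not itself a Bia\l ynicki-Birula scheme, in any dimension.

\begin{pro}\label{pro:line}
Either $H^{\xi,\Delta}_k=\Spec k$, or $H^{\xi,\Delta}_k$ has positive dimension.
\end{pro}

\begin{proof}
If some $\xi_i>0$, the translates of $I^\Delta$ along the $i$-th axis have initial ideal $I^\Delta$ and give infinitely many points. Assume now that all $\xi_i\le0$. If no outer corner $e$ and no $m\in\Delta$ satisfy $\xi(m)<\xi(e)$, then every $I\in H^{\xi,\Delta}(B)$ contains $I^\Delta$, hence equals it. If there is such a pair, we may enlarge $m$ to a maximal element of $\Delta$. For each $a\in k$, the span of $\bfx^e-a\bfx^m$ and of the other monomials of $I^\Delta$ is then an ideal in $H^{\xi,\Delta}(k)$.
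\end{proof}

\begin{pro}\label{pro:smoothpoint}
For $\xi=(1,0,\dots,0)$, every $H^{\xi,\Delta}_k$ has a smooth point. In particular, it is never isomorphic to $\Spec k[\lambda]/(\lambda^2)\times\Aff^N$.
\end{pro}

\begin{proof}
Write $I^\Delta=\bigoplus_jJ_jx_1^j$, where $J_0\subset J_1\subset\cdots$ are monomial ideals of $S=k[x_2,\dots,x_d]$. Let $r$ be minimal with $J_r=S$, and choose distinct $a_0,\dots,a_{r-1}\in k$. Let $B$ be a local Artinian $k$-algebra with residue field $k$, and let $p_j\in B\otimes S/J_j$ reduce to $a_j$. We use the same letters for lifts to $B\otimes S$. The ideal $I_p=\bigcap_{j<r}(J_j,x_1-p_j)$ has a free quotient of rank $\#\Delta$. It contains $\mu\prod_{i<j}(x_1-p_i)$ for each monomial $\mu\in J_j$, $j\le r$. Hence $\Delta$ spans the quotient, and $I_p\in H^{\xi,\Delta}(B)$.

We show by induction on $r$ that every $I\in H^{\xi,\Delta}(B)$ lifting $I_a$ is some $I_p$. We have $J_0\subset I$. By Nakayama's lemma and a comparison of ranks, the local factor of $B[\bfx]/I$ at $x_1=a_0$ is $B\otimes S/J_0$. Let $p_0$ be the image of $x_1$ in it. The product of the other factors is generated by $x_1-p_0$, so it is the quotient by $I'=(I:x_1-p_0)$. For a monomial $\mu\in J_{j+1}$, divide $\mu x_1^{j+1}-\NF(\mu x_1^{j+1})$ by $x_1-p_0$. The remainder lies in $B\otimes J_0\subset I$. So the quotient lies in $I'$, and its initial form is $\mu x_1^j$. Thus $I'$ belongs to the functor attached to $J_1\subset J_2\subset\cdots$, and the induction applies.

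The $p_j$ lift along any surjection of Artinian algebras, so $I_a$ is a smooth point.
\end{proof}

\section{Relations to literature}\label{sec:literature}

Theorem \ref{thm:cone} assembles known ideas. For monomial orders, the affine structure and the positive grading of Gr\"obner strata are found in \cite{Ro,RT,Le}, and Kambe \cite{Ka} compares such strata with Bia\l ynicki-Birula schemes. For arbitrary weights over a field, affineness follows from Drinfeld's theorem on attractors \cite{Dr}, as explained in \cite[Section~7]{EL}. The shape of the linear parts is Haiman's description of the cotangent space by arrows \cite{Ha}. We know of no earlier converse.

The closest universality results are local, and need more variables. Building on Vakil's theorem \cite{Va}, Erman \cite{Er} proved Murphy's law for the loci of homogeneous ideals in $H^n(\Aff^d)$, for $d\ge5$. Jelisiejew \cite{J1} proved it in high dimension for the attractor of the whole fixed locus of the dilation action. He then proved it up to retraction for the Hilbert schemes of $\Aff^{16}$ \cite{J2}. Non-reduced Hilbert schemes of points were later found for $d=6$ \cite{Sz} and $d=4$ \cite{J3}. Schmiermann \cite{Sc} proved Murphy's law for the torus-fixed loci of Quot schemes of points in rank at least $3$, for $d\ge4$. Whether $H^n(\Aff^3)$ is always reduced is the first problem of \cite{J4}. Our results concern its Bia\l ynicki-Birula subschemes, and they do not decide that problem.

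Several of our tools have precedents. Encoding arithmetic by collinearity conditions goes back to von Staudt and Mn\"ev; see \cite{LV} for the schematic version. The link between planar graphs and monomial ideals in three variables is developed by Miller \cite{Mi}. Contacts of homothetic triangles are a known way of representing planar graphs \cite{GLP}; what we need in addition is the control of translates in Proposition \ref{pro:packing}. Schmiermann \cite{Sc} also builds multigraded modules from graphs drawn in a hyperplane. Finally, Lemma \ref{lm:apolar} is in the spirit of Macaulay's inverse systems, and Step 2 in the proof of Theorem \ref{thm:quadratic} is a form of Buchberger's criterion.

\end{document}
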